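# A Kadison–Singer theorem for cuts, and thin spanning trees with no cost loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every $k$-edge-connected graph can be two-coloured so that every cut is split evenly up to a relative error $O(k^{-1/12})$, whatever the number of vertices. It follows that the whole edge set can be partitioned into $k$ sets that are each $O(1/k)$-thin, and that the edge-connectivity splitting problems of Bang-Jensen–Yeo and DeVos have asymptotically positive answers. We also prove that every point of the spanning tree polytope is a convex combination of trees that are $O(1)$-thin on all cuts. So globally thin trees with no cost loss exist, which settles the existence question left open by Blauth and Zenklusen.

## 1. Introduction

Graphs are finite loopless multigraphs $G=(V,E)$ with $n$ vertices. We write $\delta(S)$ for the cut of $S\subseteq V$, and $\delta_F(S)=F\cap\delta(S)$. An edge set $F$ is *$\alpha$-thin* if $|\delta_F(S)|\le\alpha|\delta(S)|$ for all $S$. Implicit constants are absolute.

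### Previous results

**Balancing all cuts.** A random two-colouring of a $k$-edge-connected graph splits every cut with relative error $O(\sqrt{\log n/k})$ (Karger [8]). The solution of the Kadison–Singer problem by Marcus, Spielman and Srivastava [11] removes the $\log n$ if all effective resistances are at most $1/k$. This hypothesis is much stronger than edge-connectivity. Anari and Oveis Gharan [2] showed that it cannot be restored for all edges by adding a quadratic form dominated by the cuts.

**Thin trees.** Goddyn conjectured that highly edge-connected graphs have thin spanning trees. Thinness $O(\log n/(k\log\log n))$ was obtained in [3], and $\operatorname{poly}(\log\log n)/k$ in [2]. In 2026 OpenAI [12] proved the optimal bound $O(1/k)$ and gave a polynomial-time algorithm. These results find one thin subgraph, which is free to avoid inconvenient edges. They do not partition the graph.

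**Splitting connectivity.** Let $f(a,b)$ be the least $k$ such that every $k$-edge-connected graph splits into an $a$-edge-connected and a $b$-edge-connected spanning subgraph. Bang-Jensen and Yeo asked whether $f(a,a)=2a+O(1)$, and DeVos whether $f(a,b)\le a+b+2$; see [13]. Tree packing gives $f(a,b)\le2(a+b)$. A recent preprint [16] splits a $k$-edge-connected graph into parts of connectivity $(1-\eta)k$ and $c(\eta)k$, for some $c(\eta)>0$.

**Costs.** Given a point $x$ of the spanning tree polytope and costs $c$, one wants a tree of cost at most $c^\top x$ that crosses each cut $O(x(\delta(S)))$ times. This is known for vertex cuts [15] and, by Blauth and Zenklusen [5], for any laminar family of cuts. For all cuts, [12] loses a constant factor in cost, and [5] leaves open whether the loss can be avoided.

### New results

**Theorem 1.** *Let $F\subseteq E$, and suppose that the ends of each edge of $F$ are joined by $k$ edge-disjoint paths in $G$. Then there are signs $\sigma\in\{\pm1\}^F$ with*
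$$|\sigma(\delta_F(S))|\le O(k^{-1/12})\,|\delta(S)|\qquad\text{for all }S\subseteq V.$$

**Corollary 2.**

(a) *If $x\in\mathbb R_{\ge0}^E$ has minimum cut at least $\lambda\ge1$, there is a random $z$ with $z_e\in\{\lfloor x_e\rfloor,\lceil x_e\rceil\}$ and $\mathbb Ez=x$ that always satisfies $z(\delta(S))=(1\pm O(\lambda^{-1/12}))\,x(\delta(S))$ for all $S$.*

(b) *If $G$ is $k$-edge-connected and $1\le m\le k$, then $E$ can be partitioned into $m$ sets, each containing a fraction $(1\pm O((m/k)^{1/12}))/m$ of every cut. In particular, $E$ is a union of $k$ sets that are $O(1/k)$-thin.*

(c) *$f(a,b)\le a+b+O((a+b)^{11/12})$.*

(d) *For $0<\eta<1$, a graph with $t$ edge-disjoint spanning trees has at least $(1-\eta)t$ edge-disjoint spanning trees that are each $O(\eta^{-12}/t)$-thin.*

**Theorem 3.** *There is an absolute constant $C$ such that every point $x$ of the spanning tree polytope is a convex combination of spanning trees $T$ satisfying*
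$$|\delta_T(S)|\le C\,x(\delta(S))\qquad\text{for all }S\subseteq V.$$
*Equivalently, for every $c\in\mathbb R^E$ some such tree has $c(T)\le c^\top x$.*

Each theorem implies the existence of $O(1/k)$-thin trees, and the proofs do not use [12]. The results are existential: I do not obtain polynomial-time algorithms.

### Method

As in [2], we test against a nonnegative combination of cuts, that is, an $\ell_1$ metric. In such a metric a highly connected graph has a spanning tree much shorter than its total edge length. A short connected set looks like a line at most locations and scales. This is a metric relative of the travelling salesman theorems of Jones [7] and Schul [14].

It follows that almost all edge length is of two kinds. *Dense* edges have small effective resistance after their ends are moved slightly, and we sign them using Kadison–Singer. *Linear* edges behave like nested intervals, and we sign them from long to short by feeding back the accumulated error, as in sigma–delta quantization. A fixed-point argument passes from one metric to all cuts.

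For Theorem 3 we halve a tree packing repeatedly inside a face of the polytope, and finish with the Lagrangian argument of [5]. As far as I know, repeated halving and a fixed point also appear in [12], and I claim no novelty for that outline.

## 2. Notation and quoted results

Let $\chi_S(u,v)$ be $1$ if $S$ separates $u$ from $v$, and $0$ otherwise. For an edge or a path, $\chi_S$ refers to its two ends. Weights $\mu_S\ge0$ define the *cut metric* $d=d_\mu=\sum_S\mu_S\chi_S$. Distinct points may have distance zero. For a function $c$ on vertex sets, put $\langle\mu,c\rangle=\sum_S\mu_Sc(S)$. Balls $B(v,r)$ are closed.

A *scale* is a number $2^j$ with $j\in\mathbb Z$. An edge $e$ of positive length has the scale $s(e)$ defined by $s(e)\le d(e)<2s(e)$. Throughout, $\varepsilon$ is a sufficiently small power of two, and $\ell=\log_2(1/\varepsilon)$.

We use three known results.

**(T1)** (Kyng–Luh–Song [9], extending [11].) If $\sum_i w_iw_i^\top\preceq AI$ and $|w_i|^2\le\eta$ for all $i$, then some signs satisfy $\|\sum_i\sigma_iw_iw_i^\top\|\le4\sqrt{A\eta}$.

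**(T2)** (The Steiner forest relaxation has integrality gap at most $2$ [1, 6].) Under the hypothesis of Theorem 1, for any lengths $d\ge0$ there is a forest $H\subseteq E$ that connects the ends of every edge of $F$ and has $d(H)\le2d(E)/k$.

**(T3)** (Matroid union.) In a matroid on $E$ with rank function $r$, the unions of $k$ independent sets form a matroid. In it, $A$ has rank $\min_{\Phi\subseteq E}(|A\setminus\Phi|+k\,r(\Phi))$. In particular, $A$ contains $k$ disjoint bases if and only if $|A\setminus\Phi|\ge k(r(E)-r(\Phi))$ for all $\Phi$.

## 3. The structure of one metric

### 3.1 Most balls look like lines

Let $(V,d)$ be a finite pseudometric space with a spanning tree of length $W$, and let $R\ge10$. For each scale $\rho$, fix a maximal set $N_\rho\subseteq V$ with pairwise distances at least $\rho$. Call $X\subseteq N_\rho$ *straight* if some $t:X\to\mathbb R$ satisfies
$$\bigl||t(x)-t(y)|-d(x,y)\bigr|\le\rho/4\qquad(x,y\in X).$$
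A straight set in a ball of radius $R\rho$ has at most $3R$ points. Call $v\in N_\rho$ *bent* if $N_\rho\cap B(v,R\rho)$ is not straight, and let $b_\rho$ be the number of bent points.

**Lemma 4.** $\sum_\rho\rho\,b_\rho=O(R^2\log R)\,W$.

*Proof.* Identify points at distance zero and embed $V$ isometrically in a normed space. Each bent $v$ has a *witness*: a non-straight subset of $N_\rho\cap B(v,R\rho)$ that contains $v$ and has at most $4R$ points. Let $X_\rho$ be the union of one witness for each bent point.

Let $\Gamma$ be a power of two, to be chosen below, and put $Z_\rho=\bigcup_{i\ge0}X_{\Gamma^i\rho}$. Let $\tau(\rho)$ be the infimum length of a tree in the normed space whose vertices include $Z_\rho$. Then $\tau(\Gamma\rho)\le\tau(\rho)\le W$. We claim that
$$\rho\,b_\rho\le O(R^2)\bigl(\tau(\rho)-\tau(\Gamma\rho)\bigr)+O(R^2)\,\rho\,|Z_{\Gamma\rho}|.\tag{1}$$
This suffices. Summed over $\rho$, the first terms give $O(R^2\log\Gamma)W$. The second terms give $O(R^3/\Gamma)\sum_\rho\rho b_\rho$, which is absorbed by the left side for a suitable $\Gamma=O(R^3)$.

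To prove (1), rescale so that $\rho=1$, and assume $b_1>0$. Take any tree $T$ containing $Z_1$, and subdivide its edges to length at most $1/100$. Put $\eta=1/(100R)$. In the complete graph on $V(T)$, price the edges of $T$ at their length and all other pairs at $1+\eta$ times their length. Let $T'$ be a cheapest tree containing $Z_\Gamma$, with all leaves in $Z_\Gamma$. It is empty if $Z_\Gamma$ is empty.

Let $D$ be the length of $T\setminus T'$. Since $T'$ is no more expensive than $T$, the length of $T'\setminus T$ is at most $D/(1+\eta)$. Hence
$$D\le O(R)\bigl(d(T)-\tau(\Gamma)\bigr).\tag{2}$$

Call $x\in X_1$ *lost* if no vertex of $T'$ is within $1/10$ of it. A path of $T$ leaving a lost point has an initial part that has length at least $1/10$, stays within $0.11$ of the point, and uses no edge of $T'$. These parts are disjoint, so at most $10D$ points are lost. For every other $x\in X_1$, choose $x'\in V(T')$ within $1/10$ of $x$.

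Call a vertex of $T'$ a *node* if it lies in $Z_\Gamma$ or has degree at least three. The nodes cut $T'$ into at most $2|Z_\Gamma|$ paths, called *branches*. The points $x'$ are at least $0.8$ apart, so only $O(R|Z_\Gamma|)$ of them are within $T'$-distance $10R$ of a node. Call $x$ *regular* if it is not lost and $x'$ is not one of these.

Let $x,y$ be regular with $d(x,y)\le2R$. Follow the path of $T'$ from $x'$ towards $y'$, stopping at $y'$ or at the first node. Deleting this subpath, apart from its ends, and adding the edge $x'y'$ gives another tree containing $Z_\Gamma$. By minimality, the subpath has length at most $(1+\eta)d(x',y')<10R$. It therefore ends at $y'$, and its length differs from $d(x,y)$ by at most $1/4$.

So the regular points in any ball of radius $R$ are represented on a single branch, and position along that branch shows that they form a straight set. Consequently every witness contains an irregular point, and every irregular point is within $R$ of at most $3R$ regular points. Thus $b_1\le O(R)(D+R|Z_\Gamma|)$. Together with (2), this proves (1). ∎

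### 3.2 Two elementary lemmas

**Lemma 5.** *Every multigraph, with loops allowed, has a subgraph in which every edge has effective resistance at most $\varepsilon$, such that the remaining edges can be oriented with out-degrees $O(\ell/\varepsilon)$.*

*Proof.* Repeatedly delete an edge whose current effective resistance exceeds $\varepsilon$. Loops have resistance zero.

Suppose that $p$ vertices span $m$ deleted edges. Insert these edges into the empty graph on those vertices, in reverse order of deletion. By Rayleigh monotonicity, each has resistance greater than $\varepsilon$ when inserted. Fewer than $p$ of them are bridges when inserted, and these leave the number of maximal spanning forests unchanged. By Kirchhoff's formula, each other insertion multiplies that number by at least $1/(1-\varepsilon)\ge e^\varepsilon$.

The final number is at most $\prod_v(1+\deg v)\le(1+2m/p)^p$. So $\varepsilon(m/p-1)\le\ln(1+2m/p)$, which gives $m/p=O(\ell/\varepsilon)$. The deleted edges therefore form an $O(\ell/\varepsilon)$-degenerate graph, which has the required orientation. ∎

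**Lemma 6.** *Let $\mathcal I$ be a family of distinct nontrivial paths in a tree $H$ whose edge sets are laminar. The children of a member are the maximal members properly contained in it. For every $S$,*
$$\sum_{I\in\mathcal I}\Bigl|\chi_S(I)-\sum_{I'\text{ child of }I}\chi_S(I')\Bigr|\le2|\delta_H(S)|.$$

*Proof.* Without absolute values, the terms add up to the sum of $\chi_S(I)$ over maximal members, which is nonnegative. So it suffices to bound the positive terms by $|\delta_H(S)|$. A positive term equals $1$, and arises only if $I$ has an odd number of edges in $\delta_H(S)$ while each child has an even number. Then some edge of $\delta_H(S)$ lies in $I$ and in no child of $I$. Different members give different edges. ∎

### 3.3 Dense edges and linear edges

A *dense system* consists of an edge set $K$, a partition of $K$ into sets $K_s$, and maps $\varphi_s:V\to V$, with the following property. In each multigraph $\{\varphi_s(u)\varphi_s(v):uv\in K_s\}$, all edges have effective resistance at most $\varepsilon$. The *displacement* of the system is
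$$\operatorname{disp}(S)=\sum_s\sum_{uv\in K_s}\bigl(\chi_S(u,\varphi_s(u))+\chi_S(v,\varphi_s(v))\bigr).$$

Let $d=d_\mu$, and let $H$ be a rooted tree on $V$ of length $W$. At every vertex other than the root and the leaves, link the parent edge to a child edge that begins a longest downward path. This partitions the edges of $H$ into downward paths, which we call *spines*.

**Proposition 7.** *Every edge set $F$ on $V$ has a partition $F=J\cup K\cup\Lambda_1\cup\dots\cup\Lambda_q$, with $q\le\varepsilon^{-3}$, such that the following hold.*

1. *$d(J)\le\varepsilon\,d(F)+\varepsilon^{-5}W$.*
2. *$K$ carries a dense system with $\langle\mu,\operatorname{disp}\rangle\le2\varepsilon\,d(F)$.*
3. *Each $e=ab\in\Lambda_i$ has positive length and a* territory *$B_e\subseteq V$. For each end $z$ of $e$ there are nontrivial subpaths $I(e,z)\subseteq P(e,z)$ of a spine. These satisfy:*
   - **(L1)** *Within $\Lambda_i$, edges of equal scale have disjoint territories, and unequal scales differ by a factor of at least $\varepsilon^{-2}$.*
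   - **(L2)** *$B_e$ contains $P(e,z)$ and an upward path of $H$, possibly trivial, from $z$ to $P(e,z)$.*
   - **(L3)** *One end of $I(e,z)$ is within $7\varepsilon s(e)$ of $a$, and the other is within $7\varepsilon s(e)$ of $b$.*
   - **(L4)** *One of the two paths $I(e,z)$ is designated $I(e)$. If $e\ne f$ lie in $\Lambda_i$ and $I(e),I(f)$ share an edge, then their scales differ, and the path of smaller scale is properly contained in the other.*

*Proof.* To *discard* an edge is to put it in $J$. First discard all edges of length zero.

**Dense edges.** For each scale $s$, let $\varphi_s$ send each vertex to a nearest point of $N_{\varepsilon s}$. Apply Lemma 5 to the images of the edges of scale $s$, and let $K_s$ be the edges it keeps. This gives item 2.

The other edges are now oriented. Apply Lemma 4 with $R=50/\varepsilon$, and discard each edge whose tail is mapped to a bent point. The discarded length is at most
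$$\sum_s2s\cdot O(\ell/\varepsilon)\,b_{\varepsilon s}=O(\ell^2\varepsilon^{-4})W.$$

**Classes.** For a remaining edge $e=ab$ with tail $a$ and scale $s$, put $B_e=B(a,20s)$. Since $\varphi_s(a)$ is not bent, there is a map $t:B_e\to\mathbb R$ with $t(a)=0$ and
$$\bigl||t(x)-t(y)|-d(x,y)\bigr|\le3\varepsilon s\qquad(x,y\in B_e).\tag{3}$$
At most $3R$ points of $N_{\varepsilon s}$ are within $50s$ of $\varphi_s(a)$. Hence $B_e$ meets the territories of only $O(R\ell/\varepsilon)$ edges of the same scale. Colour the edges of each scale greedily so that equal colours have disjoint territories. Also record $\log_2s$ modulo $2\ell$. This gives $q=O(\ell^2\varepsilon^{-2})$ classes satisfying (L1).

Fix a class $\Lambda$. We obtain (L2)–(L4) by discarding length $O(W/\varepsilon)+O(\varepsilon^2)d(\Lambda)$ from it. Summing over the classes then gives item 1.

We use the following *marking step* twice. Some edges each mark at most three vertices, and we discard every edge whose territory contains a vertex marked by an edge of larger scale. By (L1), one mark discards at most one edge of each smaller scale. So the step costs $O(\varepsilon^2)d(\Lambda)$.

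**Paths through the territory.** Discard an edge of scale $s$ if its territory contains an end of an edge of $H$ longer than $\varepsilon s$, or an end of a spine of length at least $s/2$. Each such end discards at most one edge per scale. Summing geometric series, the total loss is $O(W/\varepsilon)$.

Let $z$ be an end of a remaining edge $e=ab$ of scale $s$. Climb from $z$ to the first vertex $u$ that lies on a spine of length at least $s/2$. It exists because $d(a,b)\ge s$, so the root lies on such a spine. The climb has length less than $s/2$. Indeed, its last edge lies on a spine shorter than $s/2$, and that spine contains a longest downward path beginning with this edge. Thus $|t(u)|\le3s$.

Walk from $u$ in both directions along its long spine, stopping in each direction as soon as $|t|\ge10s$. By the last discard and (3), the walk stays in $B_e$, does not reach an end of the spine, and changes $t$ by at most $4\varepsilon s$ per step. Let $P(e,z)$ be the resulting path, with ends $x$ and $y$. It satisfies (L2).

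**Hairpins.** Call $P(e,z)$ a *hairpin* if $t(x)$ and $t(y)$ have the same sign. In that case (3) gives
$$d(x,u)+d(u,y)-d(x,y)\ge12s-7\varepsilon s\ge d(e).$$
For each edge that has a hairpin, choose one, mark $x,u,y$, and apply the marking step. The surviving chosen hairpins and their halves, split at $u$, form a laminar family. In it, the children of each hairpin are its two halves. Averaging Lemma 6 against $\mu$ shows that the corresponding edges have total length at most $2W$. Discard them.

**Intervals.** On each remaining path $P(e,z)$, the function $t$ passes between $-10s$ and $10s$ in steps of at most $4\varepsilon s$. By (3), the path has a vertex within $7\varepsilon s$ of $a$ and a vertex within $7\varepsilon s$ of $b$. Let $I(e,z)$ be the subpath between them. This gives (L3).

Finally put $I(e)=I(e,a)$, mark its two ends, and apply the marking step. A surviving path $I(e)$ contains no end of a designated path of larger scale. So it lies properly inside that path or is edge-disjoint from it. Together with (L1), this gives (L4). ∎

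## 4. From one metric to all cuts

Ignore sets $S$ with $\delta(S)=\emptyset$, for which there is nothing to prove. Let
$$\Delta=\{\mu\ge0:d_\mu(E)=1\}.$$
The minimax theorem would mix decompositions made for unrelated metrics. We need them to be compatible with one common metric. The following standard argument, in the style of Nash and Ky Fan, provides this.

**Lemma 8.** *Let $\eta>0$. Suppose that each $\mu\in\Delta$ has an open neighbourhood $U_\mu$ in $\Delta$ and a function $c_\mu$ with $\langle\mu,c_\mu\rangle\le\eta$. Then there are $\mu^*\in\Delta$ and a finitely supported random $\mu$ such that $\mu^*\in U_\mu$ always, and*
$$\mathbb E\,c_\mu(S)\le2\eta|\delta(S)|\qquad\text{for all }S.$$

*Proof.* Shrink $U_\mu$ so that $\langle\nu,c_\mu\rangle<2\eta$ for all $\nu\in U_\mu$. Take a finite subcover $(U_{\mu_i})$ and a subordinate partition of unity $(\alpha_i)$. The function $c^\nu=\sum_i\alpha_i(\nu)c_{\mu_i}$ is continuous in $\nu$ and satisfies $\langle\nu,c^\nu\rangle<2\eta$.

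Identify $\nu$ with the probability vector $p_S=\nu_S|\delta(S)|$, and put $z_S=(c^\nu(S)/|\delta(S)|-2\eta)_+$. By Brouwer's theorem, the map $p\mapsto(p+z)/(1+\sum_Sz_S)$ has a fixed point. At that point $z=(\sum_Sz_S)\,p$.

If $z\ne0$ there, then $c^\nu(S)>2\eta|\delta(S)|$ whenever $p_S>0$. This contradicts $\langle\nu,c^\nu\rangle<2\eta$, so $z=0$. Let $\mu^*$ be the fixed point, and choose $\mu_i$ with probability $\alpha_i(\mu^*)$. ∎

A mixture of dense systems can be encoded by a single family of vectors.

**Lemma 9.** *Suppose that a random dense system satisfies $\mathbb E\operatorname{disp}(S)=O(\varepsilon)|\delta(S)|$ for all $S$. Let $K^*=\{e:\Pr[e\in K]\ge1/3\}$. There are vectors $(u_e)_{e\in K^*}$ with $|u_e|^2\le9\varepsilon$ and $\sum u_eu_e^\top\preceq9I$ such that, for all $\sigma\in[-1,1]^{K^*}$ and all $S$,*
$$|\sigma(\delta_{K^*}(S))|\le\Bigl(\Bigl\|\sum_e\sigma_eu_eu_e^\top\Bigr\|+O(\sqrt\varepsilon)\Bigr)|\delta(S)|.$$

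*Proof.* Orient $E$ arbitrarily. For one outcome, let $D_0$ be the coordinate projection of $\mathbb R^E$ onto $\mathbb R^K$. Let $\Pi_0$ be the orthogonal projection onto
$$\bigoplus_s\bigl\{(g(\varphi_s(u))-g(\varphi_s(v)))_{uv\in K_s}:g\in\mathbb R^V\bigr\}\subseteq\mathbb R^K.$$
The diagonal entries of $\Pi_0$ on $K$ are effective resistances, so they are at most $\varepsilon$.

Let $x\in\{0,\pm1\}^E$ be the signed indicator of $\delta(S)$, so that $|x|^2=|\delta(S)|$. The quantity $x^\top(D_0-\Pi_0)x$ is the squared distance from $D_0x$ to the displayed subspace. Taking $g=1_S$ shows that it is at most $2\operatorname{disp}(S)$.

Put $D=\mathbb ED_0$ and $\Pi=\mathbb E\Pi_0$. Then $0\preceq\Pi\preceq D\preceq I$, and therefore
$$|(D-\Pi)x|^2\le x^\top(D-\Pi)x=O(\varepsilon)|x|^2.$$
Define $u_e=\Pi^{1/2}1_e/D_{ee}$ for $e\in K^*$. The two bounds on these vectors follow from $D_{ee}\ge1/3$.

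Put $y=\Pi^{1/2}x$, so that $|y|\le|x|$. Then $x_e-\langle u_e,y\rangle=((D-\Pi)x)_e/D_{ee}$. By Cauchy–Schwarz,
$$\sum_{e\in K^*}\bigl|x_e^2-\langle u_e,y\rangle^2\bigr|=O(\sqrt\varepsilon)|x|^2.$$
Since $\sigma(\delta_{K^*}(S))=\sum_{e\in K^*}\sigma_ex_e^2$, the lemma follows. ∎

## 5. Balancing all cuts

We prove a slightly stronger form of Theorem 1, which is needed in Section 7.

**Theorem 1′.** *In Theorem 1, suppose that $F$ is partitioned into groups of size at most $k$. There is a random signing with $\mathbb E\sigma=0$ that always satisfies the conclusion of Theorem 1, and has $\mathbb E|\sigma(Q)|=O(k^{23/24})$ for every group $Q$.*

*Proof.* We may assume that $k$ is large. Choose $\varepsilon$ with $k^{-1/6}\le\varepsilon<2k^{-1/6}$.

**One metric.** For $\mu\in\Delta$, (T2) gives a forest $H$ of length $W\le2\varepsilon^6$. Apply Proposition 7 to each tree of $H$. Taking unions gives $F=J\cup K\cup\Lambda$, where $\Lambda$ is the union of all the classes.

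For $e\in\Lambda$, let $\pi(e)$ be the edge of its class whose designated path is the parent of $I(e)$ in the laminar family (L4). If there is none, put $\pi(e)=\bot$. Define
$$\operatorname{def}(S)=\sum_{f\in\Lambda}\Bigl|\chi_S(f)-\sum_{e:\,\pi(e)=f}\chi_S(e)\Bigr|.$$
Each edge occurs in at most two terms. By (L3), replacing every edge $e$ by $I(e)$ changes $\langle\mu,\operatorname{def}\rangle$ by at most $28\varepsilon$. Lemma 6 then gives $\langle\mu,\operatorname{def}\rangle\le28\varepsilon+2\varepsilon^{-3}W$. Hence the function
$$c_\mu(S)=|\delta_J(S)|+\operatorname{disp}(S)+\operatorname{def}(S)$$
has $\langle\mu,c_\mu\rangle=O(\varepsilon)$.

**All cuts.** Let $U_\mu$ consist of those $\nu$ with $d_\nu(\pi(e))>d_\nu(e)$ whenever $\pi(e)\ne\bot$. It is open, and it contains $\mu$ by (L4). Lemma 8 gives a random decomposition $\omega=(J,K,\Lambda,\pi)$ with
$$\mathbb E_\omega\bigl[|\delta_J(S)|+\operatorname{disp}(S)+\operatorname{def}(S)\bigr]=O(\varepsilon)|\delta(S)|\quad\text{for all }S.\tag{4}$$
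In every outcome, parents are strictly longer than their children in the single metric $d_{\mu^*}$.

Let $K^*$ be as in Lemma 9, and put $p_e=\Pr_\omega[e\in\Lambda]$. Define
$$\Lambda^*=\{e\in F\setminus K^*:p_e\ge1/3\},\qquad J^*=F\setminus(K^*\cup\Lambda^*).$$
We sign these three sets separately.

**Signing $J^*$.** Use independent uniform signs. Each edge of $J^*$ lies in $J$ with probability at least $1/3$. So (4) gives $|\delta_{J^*}(S)|=O(\varepsilon)|\delta(S)|$. Also $\mathbb E|\sigma(Q\cap J^*)|\le\sqrt k$.

**Signing $K^*$.** Append one new coordinate for each group to the vectors of Lemma 9. Give $u_e$ the entry $k^{-1/2}$ in the coordinate of its own group and zero in the others. The new vectors have squared norm $O(\varepsilon)$, and their outer products sum to at most $18I$.

By (T1), some signed sum of these outer products has norm $O(\sqrt\varepsilon)$. The same bound holds for its diagonal blocks. Therefore $|\sigma(\delta_{K^*}(S))|=O(\sqrt\varepsilon)|\delta(S)|$ and $|\sigma(Q\cap K^*)|=O(\sqrt\varepsilon\,k)$.

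**Signing $\Lambda^*$.** Put $\beta=\varepsilon^{-1/2}$ and $g(\bot)=0$. Process all edges of $F$ in order of decreasing $d_{\mu^*}$-length. When $e$ is reached, $g$ is already defined on all its possible parents. Put
$$h(e)=\mathbb E_\omega[g(\pi(e))\mid e\in\Lambda],$$
with $h(e)=0$ if $p_e=0$. If $e\notin\Lambda^*$, set $g(e)=h(e)$. If $e\in\Lambda^*$, choose a random sign $\sigma_e$ whose conditional mean is $-h(e)/\beta$ truncated to $[-1,1]$, and set
$$g(e)=h(e)+\sigma_e/p_e.$$
If $|h(e)|\ge\beta$, the sign opposes $h(e)$. By induction, $|g|\le\beta+3$ always.

For every realization of the signs,
$$
\begin{aligned}
\sigma(\delta_{\Lambda^*}(S))
&=\sum_{e\in F}p_e\,(g(e)-h(e))\,\chi_S(e)\\
&=\mathbb E_\omega\sum_{e\in\Lambda}\bigl(g(e)-g(\pi(e))\bigr)\chi_S(e)\\
&=\mathbb E_\omega\sum_{f\in\Lambda}g(f)\Bigl(\chi_S(f)-\sum_{e:\,\pi(e)=f}\chi_S(e)\Bigr).
\end{aligned}
$$
By (4), this has absolute value at most $(\beta+3)\,O(\varepsilon)|\delta(S)|=O(\sqrt\varepsilon)|\delta(S)|$. Since $\sqrt\varepsilon=O(k^{-1/12})$, the cut bound is proved.

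It remains to bound $\sigma(Q\cap\Lambda^*)$. For $e\in\Lambda^*$,
$$\mathbb E[g(e)^2\mid\text{earlier signs}]\le\Bigl(1-\frac2{\beta+3}\Bigr)h(e)^2+9.$$
Each $h(e)$ is a fixed convex combination of earlier values of $g$. By induction, $\mathbb Eg(e)^2$ and $\mathbb Eh(e)^2$ are at most $9(\beta+3)/2$ for all $e$. So the conditional mean of $\sigma_e$ has expected absolute value $O(\beta^{-1/2})=O(k^{-1/24})$. Subtracting the conditional means from $\sigma(Q\cap\Lambda^*)$ leaves a martingale sum of variance at most $k$. Thus $\mathbb E|\sigma(Q\cap\Lambda^*)|=O(k^{23/24})$.

Finally, multiply all signs by one independent uniform sign to get $\mathbb E\sigma=0$. ∎

### Proof of Corollary 2

(a) We round one binary digit at a time, as in [10]. First round the coordinates without bias to multiples of $2^{-N}$, with $N$ so large that the effect on cuts is negligible.

For $i=N,\dots,1$, view $2^ix$ as a multigraph. Let $F$ contain one copy of each edge of odd multiplicity, apply Theorem 1′, and replace $x$ by $x+2^{-i}\sigma$. This preserves the mean, and keeps each coordinate between its original floor and ceiling.

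While the minimum cut is at least $\lambda/2$, step $i$ changes each cut by a relative amount $O((2^i\lambda)^{-1/12})$. These errors form a geometric series. So for a large constant $\lambda_0$, the steps with $2^i\lambda\ge\lambda_0$ keep the minimum cut above $\lambda/2$ and have total error $O(\lambda^{-1/12})$. Further steps occur only if $\lambda<\lambda_0$. There are $O(1)$ of them, and each at most doubles a cut.

(b) Apply (a) to the constant vector $\theta\in[1/k,1]$. It gives a subgraph containing a fraction
$$\theta\pm O(k^{-1/12})\tag{5}$$
of every cut. Now split recursively. A piece that is to yield $j\ge2$ parts is divided in the ratio $\lfloor j/2\rfloor:\lceil j/2\rceil$.

While $jk/m\ge\lambda_0$, the piece is inductively $\Omega(jk/m)$-edge-connected, and the split has relative error $O((jk/m)^{-1/12})$. Along each branch of the recursion these errors grow geometrically, so their sum is dominated by the last. If a piece with $j\ge2$ has $jk/m<\lambda_0$, then $j$ and $k/m$ are bounded, and we may split it arbitrarily.

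(c) Put $k=a+b+2h$, where $h$ is a sufficiently large multiple of $(a+b)^{11/12}$. Apply (5) with $\theta=(a+h)/k$.

(d) Let $h$ be a large multiple of $\eta^{-12}$. The claim is trivial if $t<h$. Otherwise apply (b) with $k=t$ and $m=\lfloor t/h\rfloor$. The number of edges crossing a vertex partition is half the sum of the cuts of its parts. So by the Nash-Williams–Tutte theorem, each of the $m$ sets contains at least $(1-\eta)t/m$ disjoint spanning trees. Each set is $O(h/t)$-thin. ∎

## 6. Thin trees in a prescribed face

Let $\mathcal L$ be a laminar family of nonempty subsets of $V$ that contains $V$ and all singletons. For each non-singleton $L\in\mathcal L$, obtain $G_L$ from $G[L]$ by shrinking the maximal members of $\mathcal L$ properly contained in $L$ and deleting loops. Every edge lies in exactly one $G_L$.

Assume that each $G_L$ is connected. Let $M$ be the direct sum of their graphic matroids, with rank function $r$. Its bases are the spanning trees of $G$ that are connected on every member of $\mathcal L$.

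**Proposition 10.** *If $E$ is the union of $k$ disjoint bases of $M$, then some basis of $M$ is $O(1/k)$-thin.*

Theorem 1 is not enough here, because balancing the cuts of $G$ might disconnect some $G_L$. We show that one can keep almost $k$ disjoint bases in which the linear edges are negligible.

Let $k$ be large, choose $\varepsilon$ with $k^{-1/6}\le\varepsilon<2k^{-1/6}$, and put $k'=\lfloor(1-\varepsilon)k\rfloor$. A *packing* is a union of $k'$ disjoint bases. It is *$\mu$-optimal* if it has minimum $d_\mu$-length.

**Lemma 11.** *For every $\mu\in\Delta$ there is a dense system, with edge set $K$, such that*
$$c_\mu(S)=\operatorname{disp}(S)+\max_{Y\ \mu\text{-optimal}}|\delta_{Y\setminus K}(S)|$$
*satisfies $\langle\mu,c_\mu\rangle=O(\varepsilon)$.*

*Proof.* Write $d=d_\mu$.

**Step 1: a chain of flats.** For each scale $s$, put $A_s=\{e:d(e)<s\}$. The function $f_s(\Phi)=|A_s\setminus\Phi|+k'r(\Phi)$ is submodular, so it has a unique maximal minimizer $\Phi_s$. This set is a flat of $M$. For $s\le s'$, submodularity of $r$ and the inclusion $A_s\subseteq A_{s'}$ give
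$$f_{s'}(\Phi_s\cup\Phi_{s'})-f_{s'}(\Phi_{s'})\le f_s(\Phi_s)-f_s(\Phi_s\cap\Phi_{s'})\le0.$$
Hence $\Phi_s\subseteq\Phi_{s'}$.

Put $n_s=r(E)-r(\Phi_s)$. Comparing $\Phi_s$ with $E$ gives $|A_s\setminus\Phi_s|\le k'n_s$. On the other hand, $|E\setminus\Phi_s|\ge kn_s$. So at least $\varepsilon kn_s$ edges have length at least $s$. Since $d(E)=1$,
$$\sum_ss\,n_s\le\frac2{\varepsilon k}.\tag{6}$$

Let $Y$ be any optimal packing. It is a minimum-weight basis of the union matroid, so $|Y\cap A_s|=f_s(\Phi_s)$ by (T3). Thus $|Y\cap A_s\cap\Phi_s|\ge k'r(\Phi_s)$, which is the most that $k'$ bases can have in $\Phi_s$. This has two consequences:

- each of the $k'$ bases of $Y$ contains a basis of $\Phi_s$;
- no edge of $Y$ of scale $s$ lies in $\Phi_s$.

Let $H$ be the shortest basis in one optimal packing, rooted arbitrarily. Its length is $W\le1/k'=O(\varepsilon^6)$.

The *$s$-clusters* of $G_L$ are the components formed in $G_L$ by the edges of $\Phi_s$, regarded as subsets of $V$. Each cluster induces a subtree of $H$. The graphs $G_L$ that have more than one $s$-cluster have at most $2n_s$ such clusters in total. Call these clusters *active*.

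**Step 2: discarding negligible edges.** At most $kn_{s/\varepsilon^2}$ edges of scale $s$ lie outside $\Phi_{s/\varepsilon^2}$. By (6), these edges have total length at most $4\varepsilon$ over all scales. They and the edges of length zero contribute $O(\varepsilon)$ to $\langle\mu,c_\mu\rangle$. Every other edge of every optimal packing lies in
$$F=\{e:d(e)>0,\ e\in\Phi_{s(e)/\varepsilon^2}\setminus\Phi_{s(e)}\}.$$
Apply Proposition 7 to $F$ and $H$. It supplies the dense system. Both $J$ and $\operatorname{disp}$ contribute $O(\varepsilon)$.

Give each active cluster $C$ at most two *special* vertices. The first is its top vertex in $H$. If that vertex has a parent edge, the second is the lowest vertex of $C$ on the spine containing that edge.

From each class $\Lambda_i$, discard every edge of scale $s$ whose territory contains a special vertex of an active $s$-cluster. By (L1) and (6), the discarded length is at most $q\sum_s8sn_s=O(\varepsilon^2)$.

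A remaining edge $e$ of scale $s$ joins two active $s$-clusters of its graph $G_L$. Let $C$ be the one containing the end $z$. We claim:

$(*)$ *$C$ contains either $P(e,z)$ or the top vertex of the spine containing $P(e,z)$.*

Let $p$ be the top of $P(e,z)$. By (L2), the upward path from $z$ to $p$ lies in $B_e$, so it avoids the top of $C$. Hence $p\in C$. Suppose that $C$ misses the top of the spine. Then this spine contains the parent edge of the top of $C$. The lowest vertex of $C$ on the spine is therefore special, so it is not on $P(e,z)$. It must lie below $P(e,z)$, and so $P(e,z)\subseteq C$. This proves $(*)$.

**Step 3: counting the remaining edges in a cut.** Fix $S$. Call a remaining edge $e=ab$ of a class *visible* if $S$ separates the ends of $I(e,a)$ and also the ends of $I(e,b)$. By (L3), the number of invisible remaining edges in $\delta(S)$ has $\mu$-weighted sum at most $28\varepsilon$.

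We show that, for each class $\Lambda_i$ and each optimal packing $Y$,
$$\#\{\text{visible edges of }Y\cap\Lambda_i\}=O(\log k)\,|\delta_H(S)|.\tag{7}$$
This will finish the proof, because $qW\log k=O(\varepsilon)$.

For each edge of $\delta_H(S)$, put one token at its lower end and one at the top of its spine. Let $w(C)$ be the number of tokens in $C$, so that $w(V)=2|\delta_H(S)|$.

If $e$ is visible, then $I(e,z)$ contains an edge of $\delta_H(S)$. By $(*)$, one of that edge's tokens lies in the cluster of $z$. By (L1), different edges of the same scale give different tokens. So an $s$-cluster $C$ of $G_L$ is incident in $G_L$ with at most $w(C)$ visible edges of $\Lambda_i$ of scale $s$.

For each scale $s$ occurring in $\Lambda_i$, consider every $(s/\varepsilon^2)$-cluster $D$ that consists of $s$-clusters $C_1,\dots,C_m$ of the same $G_L$, with $m\ge2$. Call this a *split*. Number its parts so that $w(C_1)$ is largest, and call the other parts *light*. By the definition of $F$, each edge of $\Lambda_i$ of scale $s$ joins two parts of such a split, and we assign it to that split.

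Each basis of $Y$ contains a basis of $\Phi_s$, so its edges between $C_1,\dots,C_m$ form a forest on these parts. We can therefore charge its edges to distinct incident light parts. Hence at most
$$\sum_{j\ge2}\min\{k,w(C_j)\}\tag{8}$$
visible edges of $Y\cap\Lambda_i$ are assigned to the split.

By (L1) and the laminarity of $\mathcal L$, any two splits are either disjoint, or one lies inside a part of the other. We sum (8) over all splits in two ranges.

- Along a chain of nested light parts, $w$ at least doubles at each step. So each token lies in at most $1+\log_2k$ light parts of weight at most $k$. These parts contribute at most $(1+\log_2k)\,w(V)$.
- A split with $t\ge1$ light parts of weight greater than $k$ has $t+1$ parts of weight greater than $k$. So the total number of such light parts is at most the number of inclusion-minimal parts of weight greater than $k$. The minimal ones are disjoint, so there are at most $w(V)/k$ of them. These light parts contribute at most $w(V)$.

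This proves (7). ∎

*Proof of Proposition 10.* We first carry out one halving step for large $k$.

There are finitely many packings. So each $\mu$ has a neighbourhood $U_\mu$ such that, for $\nu\in U_\mu$, every $\nu$-optimal packing is $\mu$-optimal. Apply Lemmas 8 and 11, and fix a $\mu^*$-optimal packing $Y$. It is optimal for every $\mu$ in the resulting distribution. Let $K^*$ and $u_e$ be given by Lemma 9, and put $u_e=0$ outside $K^*$. Each edge of $Y\setminus K^*$ lies outside $K$ with probability at least $2/3$, so
$$|\delta_{Y\setminus K^*}(S)|=O(\varepsilon)|\delta(S)|\qquad\text{for all }S.\tag{9}$$

We also need a standard scaling of the matroid (compare [3, 4]). Represent $M$ by vectors $a_e\in\mathbb R^{r(E)}$. For $t\in\mathbb R^Y$, put
$$A(t)=\sum_{e\in Y}\exp(t_e)\,a_ea_e^\top,\qquad\psi(t)=\log\det A(t)-\frac1{k'}\sum_{e\in Y}t_e.$$
For each basis $B$ of $Y$, Cauchy–Binet gives $\log\det A(t)\ge t(B)+\text{const}$. Averaging over the $k'$ bases shows that $\psi$ is bounded below. So $\psi$ has points with arbitrarily small gradient.

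Put $v_e=\exp(t_e/2)A(t)^{-1/2}a_e$. Then $\partial_e\psi=|v_e|^2-1/k'$. For a suitable $t$, the vectors $v_e$ therefore represent $M|Y$ and satisfy
$$\sum_{e\in Y}v_ev_e^\top=I,\qquad|v_e|^2\le(1+\varepsilon)/k'.$$

Apply (T1) to the concatenated vectors $(u_e,v_e)$, $e\in Y$. Let $E'$ be the set of edges with positive sign. Lemma 9 and (9) give
$$|\delta_{E'}(S)|\le\bigl(\tfrac12+O(\sqrt\varepsilon)\bigr)|\delta(S)|.$$
The second diagonal block gives $\sum_{e\in E'}v_ev_e^\top\succeq(\frac12-O(\sqrt\varepsilon))I$. For $\Phi\subseteq Y$, take the trace on the orthogonal complement of the span of $\{v_e:e\in\Phi\}$. This yields
$$\frac{1+\varepsilon}{k'}\,|E'\setminus\Phi|\ge\bigl(\tfrac12-O(\sqrt\varepsilon)\bigr)\bigl(r(E)-r(\Phi)\bigr).$$
By (T3), $E'$ contains $(\frac12-O(k^{-1/12}))k$ disjoint bases.

Replace $E$ by the union of these bases, and repeat until the number of bases falls below a large constant. Each step multiplies $|\delta(S)|/k$ by at most $1+O(k^{-1/12})$. Since $k$ decreases geometrically, the product of these factors is bounded. Any remaining basis is then $O(1/k)$-thin in the original graph. ∎

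## 7. Exact marginals

**Lemma 12.** *In the setting of Proposition 10, there is a random basis that is always $O(1/k)$-thin and contains each edge with probability $\Omega(1/k)$.*

*Proof.* Let $T_0$ be the basis given by Proposition 10. Choose a root in each $G_L$, and orient each of the $k$ spanning trees of $G_L$ towards it. The $k$ edges leaving a non-root vertex of some $G_L$ form a *group*. The groups partition $E$.

Start with $F_0=E$ and $k_0=k$. Suppose that $F_i$ has at most $k_i$ edges in each group. Let $G_i$ consist of $F_i$ and $k_i$ additional copies of $T_0$. It is $k_i$-edge-connected, so Theorem 1′ applies to $F_i$ in $G_i$.

Let $F_{i+1}$ consist of the positive edges in those groups whose signed sum has absolute value at most $k_i^{47/48}$. It has at most
$$k_{i+1}=\bigl\lceil(k_i+k_i^{47/48})/2\bigr\rceil$$
edges in each group. By Markov's inequality, each edge of $F_i$ survives with probability at least $\frac12-O(k_i^{-1/48})$. In every outcome, each cut of $G_{i+1}$ is at most $\frac12+O(k_i^{-1/48})$ times the same cut of $G_i$.

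Stop when $k_i$ falls below a large constant. The errors again form a geometric series. So the final set is $O(1/k)$-thin, has $O(1)$ edges in each group, and contains each edge with probability $\Omega(1/k)$.

A set with at most one edge per group has out-degrees at most one in every $G_L$. Each of its components has at most one cycle, so it is a union of two independent sets. The final set is therefore a union of a bounded number of independent sets. Choose one uniformly at random, and extend it to a basis using edges of $T_0$. ∎

*Proof of Theorem 3.* Let $\mathcal P$ be the spanning tree polytope. Take a rational $z\in\mathcal P$, and delete the edges outside its support. Let $\mathcal L$ be a maximal laminar family of nonempty sets $L$ with $z(E[L])=|L|-1$. By standard uncrossing (see [15]), these equations span all subtour constraints that are tight at $z$. So the bases of the associated matroid are exactly the trees in the minimal face containing $z$.

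Write $z$ as the average of $k$ such trees, and make them disjoint by using parallel copies of edges. Lemma 12 gives a random tree $T$ in that face with
$$|\delta_T(S)|\le C_0\,z(\delta(S))\quad\text{for all }S,\qquad\Pr[e\in T]\ge\alpha z_e\quad\text{for all }e.\tag{10}$$
Here $C_0$ and $\alpha\in(0,1]$ are absolute constants, and we may take $\alpha$ rational.

We now use the Lagrangian argument of Blauth and Zenklusen [5]. Let $x\in\mathcal P$ be rational and let $c\in\mathbb R^E$. Choose an optimal vertex $z$ of
$$\min\{c^\top z:z\in\mathcal P,\ z\le x/\alpha\}.$$
It is rational. By linear programming duality, there is $p\ge0$ such that $z$ minimizes $c+p$ over $\mathcal P$ and $\alpha p^\top z=p^\top x$. The functional $c+p$ is then constant on the minimal face containing $z$. So the random tree in (10) satisfies
$$\mathbb E\,c(T)=(c+p)^\top z-\mathbb E\,p(T)\le(c+p)^\top x-\alpha p^\top z=c^\top x.$$
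It also satisfies $|\delta_T(S)|\le Cx(\delta(S))$ for all $S$, where $C=C_0/\alpha$.

Since $c$ was arbitrary, no hyperplane separates $x$ from the trees satisfying these cut bounds. Hence $x$ lies in their convex hull.

For irrational $x$, take rational points of $\mathcal P$ converging to $x$, and a subsequence along which their tree distributions converge. The limit distribution has marginals $x$, and every tree in its support satisfies the cut bounds. ∎

## References

1. A. Agrawal, P. Klein, R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.* 24 (1995).
2. N. Anari, S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. FOCS 2015; arXiv:1411.4613.
3. A. Asadpour, M. Goemans, A. Mądry, S. Oveis Gharan, A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. *Oper. Res.* 65 (2017).
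4. F. Barthe. On a reverse form of the Brascamp–Lieb inequality. *Invent. Math.* 134 (1998).
5. J. Blauth, R. Zenklusen. A framework for cost-preserving rounding with applications to laminar thin trees. arXiv:2611.18399.
6. M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24 (1995).
7. P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.* 102 (1990).
8. D. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.* 24 (1999).
9. R. Kyng, K. Luh, Z. Song. Four deviations suffice for rank 1 matrices. *Adv. Math.* 375 (2020); arXiv:1901.06731.
10. L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.* 7 (1986).
11. A. Marcus, D. Spielman, N. Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem. *Ann. of Math.* 182 (2015).
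12. OpenAI. Manuscripts on the strong thin tree conjecture and its algorithmic version, 2026. Results quoted as reported in [5] and [16].
13. D. Pritchard. $k$-edge-connectivity: approximation and LP relaxation. arXiv:1004.1917.
14. R. Schul. Subsets of rectifiable curves in Hilbert space: the analyst's TSP. *J. Anal. Math.* 103 (2007).
15. M. Singh, L. C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. *J. ACM* 62 (2015).
16. *Removing spanning trees better than Nash-Williams.* Preprint, arXiv:2612.02321.
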